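\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\Qb{{\overline{\mathbb Q}}}
\def\E{{\mathbf E}\,}
\def\O{{\mathcal O}}
\def\cC{{\mathcal C}}
\def\e{\varepsilon}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}
\title[Characteristic exponents and commensurability]{Characteristic exponents and commensurability of rational functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ and $B$ be rational functions of arbitrary degrees at least two, other than power, Chebyshev, and Latt\`es maps. We prove that the characteristic exponents of their repelling cycles agree up to rational factors if and only if $B$ is related to $A$, or to the complex conjugate of $A$, by an algebraic correspondence invariant under some iterates. In the absence of such a correspondence, only subexponentially many cycles of $A$ have an exponent that is a positive rational combination of exponents of $B$. As a consequence, we prove the conjecture of Ji and Xie on the generic injectivity of the length spectrum. We also disprove their conjecture that the length spectrum always determines the multiplier spectrum up to complex conjugation.
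\end{abstract}

\maketitle

\section{Introduction}
This paper is concerned with recovering a rational function from the absolute values of its multipliers. Let $A\in\C(z)$ have degree at least two, and let $x$ be a periodic point of $A$ of exact period $n$. We denote by $\lambda(x)$ the multiplier of $A^{\circ n}$ at $x$, by
$$\ell(x)=\frac1n\log|\lambda(x)|$$
the {\it characteristic exponent} of $x$, and by $L(A)$ the set of exponents of the repelling periodic points of $A$. Thus $L(A)$ is merely a set of positive numbers, with no periods or multiplicities attached. The function $A$ is called {\it special} if it is a Latt\`es map or is conjugate to $z^{\pm d}$ or $\pm T_d$. For special $A$ the set $L(A)$ lies in $\Q\cdot\log\deg A$ (\cite{mil}), while for all other $A$ it spans an infinite-dimensional space over $\Q$ (\cite{jxz}). We therefore consider non-special functions.

Coincidences between exponents of different functions arise from functional equations. By the theorem of Ritt \cite{ritt}, commuting non-special functions have a common iterate, so their exponents are rationally proportional. The functions $V\circ U$ and $U\circ V$, called {\it elementary transformations} of each other, have the same multipliers (\cite{rec}). Pakovich \cite{rev} showed that chains of elementary transformations produce the whole semigroup $C_B$ of functions commuting with a non-special function $B$, and that $C_B$ modulo the iterates of $B$ is a finite group $G_B$. More generally, exponents are preserved up to rational factors if $B$ is {\it semiconjugate} to $A$, that is, if $A\circ X=X\circ B$ for a non-constant rational function $X$.

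The following notion covers all these cases. We say that $A$ and $B$ are {\it commensurable} if there is an irreducible algebraic curve $\cC\subset\P^1\times\P^1$, neither vertical nor horizontal, such that
\begin{equation}\label{per}
(A^{\circ p},B^{\circ q})(\cC)=\cC
\end{equation}
for some $p,q\geq1$. One further source of coincidences is the equality $L(A)=L(\bar A)$, where $\bar A$ is obtained by complex conjugation of the coefficients. The problem is whether there are any others.

Earlier results on this problem use much more information than the set $L(A)$. The {\it multiplier spectrum} of $A$ is the sequence $S_n(A)$, $n\geq 1$, of multisets of multipliers of fixed points of $A^{\circ n}$, and the {\it length spectrum} is the sequence of multisets of their absolute values. McMullen \cite{mc} proved that, outside the flexible Latt\`es families, the multiplier spectrum determines the conjugacy class up to finitely many choices. Ji and Xie proved the same for the length spectrum \cite{jx1}, and showed that a general function is determined by its multiplier spectrum \cite{jx2} (see also \cite{zh2}). Further results for polynomials were obtained in \cite{zh1} and \cite{jxz2}. Ji and Xie conjectured that a general function is determined by its length spectrum up to complex conjugation, and that non-Latt\`es functions with the same length spectrum have equal or complex conjugate multiplier spectra (\cite{jx2}, Conjectures 1.9 and 1.10).

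We solve the problem without any assumption on periods, multiplicities, or degrees. Write $\Q\cdot L(A)$ for the set of rational multiples of elements of $L(A)$.

\begin{theorem}\label{main}
For non-special rational functions $A$ and $B$ of degree at least two the following conditions are equivalent.
\begin{enumerate}
\item[1)] $B$ is commensurable with $A$ or with $\bar A$.
\item[2)] $\Q\cdot L(A)=\Q\cdot L(B)$.
\item[3)] Every element of $L(A)$ is a linear combination of elements of $L(B)$ with positive rational coefficients.
\end{enumerate}
\end{theorem}

This is the counterpart, for all non-special rational functions, of the theorems saying that the rational multiples of lengths of closed geodesics determine the commensurability class of an arithmetic hyperbolic surface or 3-manifold (\cite{reid}, \cite{chlr}; see also \cite{pr}). In fact, a very small part of $L(A)$ is sufficient.

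\begin{theorem}\label{few}
Let $A,B_1,\dots,B_k$ be non-special rational functions of degree at least two.
\begin{enumerate}
\item[1)] Assume that no $B_i$ is commensurable with $A$ or $\bar A$. Then $A$ has at most $\exp(O(n^{4/5}))$ periodic points $x$ of period at most $n$ such that $\ell(x)$ is a linear combination of elements of $L(B_1)\cup\dots\cup L(B_k)$ with positive rational coefficients.
\item[2)] Assume that no $B_i$ is commensurable with $A$. Then the same bound holds for the points $x$ such that a positive power of $\lambda(x)$ is a product of multipliers of repelling periodic points of $B_1,\dots,B_k$.
\end{enumerate}
\end{theorem}

For instance, the exponents of the cycles in a single Cantor repeller of positive entropy determine the commensurability class of $A$ up to complex conjugation. We do not know whether the points in Theorem \ref{few} are finite in number, or whether negative coefficients can be allowed.

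The first conjecture of Ji and Xie follows in a strong form. Let $\Rat_d$ be the variety of rational functions of degree $d$.

\begin{theorem}\label{gen}
For every $d\geq2$ there is a proper Zariski closed set $\mathcal E_d\subset\Rat_d$, defined over $\Q$ and invariant under conjugacy, with the following property. If $A,B\in\Rat_d$, $A\notin\mathcal E_d$, and $L(A)\subseteq\Q\cdot L(B)$, then $B$ is conjugate to $A$ or to $\bar A$.
\end{theorem}

Their second conjecture is false: we give counterexamples of degree eleven (Theorem \ref{ex}).

The proof of Theorem \ref{few} reduces to functions defined over a number field $K$. We regard the exponents of the Galois conjugates of $x$ as a random variable $\ell_x$ on $\Gal(\Qb/K)$. The mean of this variable was used in \cite{hug} and \cite{jxz}, and we study its fluctuations. For almost all $x$ of period $n$, the variance of $\ell_x$ is at least of order $1/n$. On the other hand, if $B$ is not commensurable with $A$, then the covariance of $\ell_x$ and $\ell_y$ is $O(n^{-3/2})$ times the mean of $\ell_y$, uniformly over all non-attracting periodic points $y$ of $B$. These two estimates exclude a linear relation with positive coefficients.

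In the second section we use the group $G_B$ to describe commensurability classes. In the third section we give a criterion for commensurability in terms of curves of small degree. The fourth section deals with the distribution of Galois orbits, and the fifth with the variables $\ell_x$. The theorems above are proved in the sixth section, and the counterexamples are constructed in the seventh.

\section{The group $G_B$ and commensurability}
Throughout the paper, functions that are iterated have degree at least two. By a {\it curve} we mean an algebraic curve in $\P^1\times\P^1$, by its {\it degree} the larger of its degrees in the two variables, and by a {\it line} a vertical or horizontal line. An irreducible curve $\cC$ that is not a line is called {\it $(A,B)$-periodic} if \eqref{per} holds for some $p,q\geq1$, not necessarily equal. It is called {\it preperiodic} if $(A^{\circ k},B^{\circ l})(\cC)$ is periodic for some $k,l\geq0$. Both properties are preserved by the maps $(A^{\circ k},B^{\circ l})$.

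Periodic curves can be pushed forward by semiconjugacies. They can also be lifted, since a self-map of the finite set of components of the preimage has a periodic element. We also recall that the property of being special is invariant under passing to iterates and under semiconjugacy, in both directions (\cite{mil}, Section 4).

\begin{lemma}\label{mult}
If $x$ is a periodic point of $A$, then every $(A,B)$-periodic curve contains a point $(x,y)$ with $y$ periodic for $B$. If $x$ and $y$ are periodic and $(x,y)$ lies on a preperiodic curve, then $\lambda(x)^a=\lambda(y)^b$ for some integers $a,b\geq1$.
\end{lemma}
\begin{proof}
Choose $p,q$ in \eqref{per} so that $A^{\circ p}(x)=x$. Then $\Phi=(A^{\circ p},B^{\circ q})$ maps the finite set of points of $\cC$ over $x$ to itself, and has a periodic point there.

For the second statement, we may move $x$ and $y$ along their cycles and assume that $(x,y)$ lies on a periodic curve $\cC$. Some iterate of the lift of $\Phi$ to the normalization of $\cC$ fixes a point over $(x,y)$. Let $\kappa$ be the multiplier at this point, and $e_1,e_2$ the local degrees of the projections. Then $\kappa^{e_1}$ is a positive power of $\lambda(x)$, and $\kappa^{e_2}$ is a positive power of $\lambda(y)$.
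\end{proof}

We need some notions from \cite{inv}, Section 2. An {\it orbifold} $\O$ is a function $\nu:\P^1\to\mathbb N$ that equals one outside a finite set of {\it singular} points. The cases of one singular point, and of two singular points with different values of $\nu$, are excluded. Set $\chi(\O)=2-\sum_z(1-1/\nu(z))$. If $\chi(\O)<0$, then $\chi(\O)\leq-1/42$. If $\chi(\O)\geq0$, then there are at most four singular points, and the values of $\nu$ at them are $\{l,l\}$, or $\{2,2,l\}$, or belong to a finite list. A rational function $A:\O_1\to\O_2$ is a {\it minimal holomorphic map} if
$$\nu_2(A(z))=\nu_1(z)\gcd\big(\deg_zA,\nu_2(A(z))\big),\qquad z\in\P^1.$$
Such maps are closed under composition and satisfy $\chi(\O_1)\leq\chi(\O_2)\deg A$. A {\it generalized Latt\`es map} is a minimal holomorphic self-map of an orbifold with $\nu\not\equiv1$.

\begin{theorem}[\cite{inv}, Section 2.3 and Theorems 1.1, 1.2, 4.14]\label{pak} \
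\begin{enumerate}
\item[1)] Special functions are generalized Latt\`es maps. A function is a generalized Latt\`es map if and only if one of its iterates is.
\item[2)] For non-special $A$ there exist a function $F$ that is not a generalized Latt\`es map, and a finite group $\Lambda$ of M\"obius transformations commuting with an iterate of $F$, such that $A\circ\theta=\theta\circ F$ for a generator $\theta$ of $\C(z)^\Lambda$. Here $\theta$ is the universal covering of the unique maximal orbifold of which $A$ is a minimal holomorphic self-map.
\item[3)] If $F$ and $F'$ are commensurable and are not generalized Latt\`es maps, then $F^{\circ p}=U\circ V$ and $F'^{\circ q}=V\circ U$ for some $U,V\in\C(z)$ and $p,q\geq1$.
\item[4)] If $F$ is not a generalized Latt\`es map, then every $(F,F)$-periodic curve is parametrized by two functions commuting with an iterate of $F$.
\end{enumerate}
\end{theorem}

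The next theorem provides a common quotient for a whole commensurability class.

\begin{theorem}\label{base}
For every non-special function $A$ there is a non-special function $Q$ with the following properties.
\begin{enumerate}
\item[1)] Every non-special function commensurable with $A$, in particular $A$ itself, is semiconjugate to an iterate of $Q$.
\item[2)] Every $(Q,Q)$-periodic curve has the form $y=Q^{\circ k}(x)$ or $x=Q^{\circ k}(y)$, $k\geq0$.
\end{enumerate}
If $A$ is defined over $\Qb$, then $Q$ and the semiconjugacy for $A$ can be defined over $\Qb$.
\end{theorem}
\begin{proof}
Take $F,\Lambda,\theta$ as in Theorem \ref{pak}. By a theorem of Beaumont (\cite{bea}, Corollary 1.4), there is an iterate $P$ of $F$ such that every function commuting with some iterate of $F$ belongs to $C_P$. We first construct non-constant functions $\pi$ and $Q$ such that
\begin{equation}\label{pi}
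\pi\circ X=Q^{\circ j(X)}\circ\pi\qquad\text{for all }X\in C_P,
\end{equation}
with suitable integers $j(X)\geq0$.

Let $\Omega$ be the union of the fields $\C(z_0)\subset\C(z_1)\subset\cdots$, where $z_k=P(z_{k+1})$. Each $X\in C_P$ defines an endomorphism $\tau_X$ of $\Omega$ by $\tau_X(z_k)=X(z_k)$, and $\sigma=\tau_P$ is an automorphism commuting with all $\tau_X$. By \cite{rev}, Section 3, the quotient $G_P$ of $C_P$ by the iterates of $P$ is a finite group. Hence all $\tau_X$ are automorphisms, and the maps $\tau_X\sigma^{-k}$ form a group $G$ in which $\langle\sigma\rangle$ is central and has finite index. Therefore the homomorphism
$$\tau_X\sigma^{-k}\longmapsto \deg X/(\deg P)^k$$
has finite kernel $\Gamma$ and infinite cyclic image. Choose $\rho\in G$ that maps to the generator greater than one. Then some positive power of $\rho$ is a positive power of $\sigma$, and every $\tau_X$ lies in $\rho^j\Gamma$ for some $j\geq0$.

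Let $t_0\in\Omega$ be a non-constant element fixed by $\Gamma$. Since $\sigma$ maps each field $\C(z_l)$ into itself, all the elements $\rho^j(t_0)$, $j\geq0$, lie in one such field. Replacing $t_0$ by $\sigma^l(t_0)$, we may assume that $l=0$. By the L\"uroth theorem these elements generate a field $\C(t)$ with $t=\pi(z_0)$. Since $\Gamma$ is normal, it fixes $t$. Finally, $\rho(t)=Q(t)$ for some rational function $Q$, and \eqref{pi} follows.

Taking $X=F$ in \eqref{pi}, we see that $\deg Q\geq2$ and that $Q$ is non-special. Every $(Q,Q)$-periodic curve is the image under $(\pi,\pi)$ of an $(F,F)$-periodic curve, so 2) follows from \eqref{pi} and Theorem \ref{pak}, 4). For $X\in\Lambda$ we have $j(X)=0$. Hence $\pi=\pi_A\circ\theta$, and $\pi_A\circ A=Q^{\circ j(F)}\circ\pi_A$.

Now let $B$ be non-special and commensurable with $A$, and let $F',\Lambda',\theta'$ correspond to $B$. By Theorem \ref{pak}, 3), we have $F^{\circ p}=U\circ V$ and $F'^{\circ q}=V\circ U$. Replacing $V$ by $V\circ F^{\circ kp}$ multiplies $p$ and $q$ by $k+1$, so we may assume that $\Lambda'$ commutes with $V\circ U$. Set
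$$\pi'=\pi\circ U\circ V\circ U=Q^{\circ j_0}\circ\pi\circ U,\qquad j_0=j(U\circ V).$$
If $Y$ commutes with $V\circ U$, then $X=U\circ Y\circ V$ belongs to $C_P$. Moreover, $j(X)\geq j_0$ and
$$\pi'\circ Y=\pi\circ X\circ U=Q^{\circ(j(X)-j_0)}\circ\pi'.$$
Taking $Y\in\Lambda'$ and then $Y=F'$, we conclude as above that $B$ is semiconjugate to an iterate of $Q$.

If $A$ is defined over $\Qb$, then by uniqueness so is the orbifold in Theorem \ref{pak}, 2), and we can choose $\theta$ and $F$ over $\Qb$. Since $C_P$ contains finitely many functions of each degree, they are defined over $\Qb$ too. Thus $\pi$ and $Q$ can be constructed with $\Qb$ in place of $\C$.
\end{proof}

\begin{corollary}\label{con}
The special functions form a constructible subset of $\Rat_d$, and the pairs of commensurable non-special functions form a constructible subset of $\Rat_d\times\Rat_{d'}$. Both sets are defined over $\Q$.
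\end{corollary}
\begin{proof}
A function $A$ is special if and only if $\nu(A(z))=\nu(z)\deg_zA$ for some $\nu:\P^1\to\{1,2,3,4,6,\infty\}$ that differs from one at no more than four points (\cite{mil}, Section 4). This condition is constructible.

Non-special functions $A$ and $B$ are commensurable if and only if
$$\pi_A\circ A=Q^{\circ k}\circ\pi_A,\qquad \pi_B\circ B=Q^{\circ l}\circ\pi_B$$
for some non-constant $Q,\pi_A,\pi_B$ and $k,l\geq1$. Indeed, necessity follows from Theorem \ref{base}. Conversely, $(A^{\circ l},B^{\circ k})$ maps the curve $\pi_A(x)=\pi_B(y)$ into itself, so one of its components is periodic. The numbers $\deg Q$, $k$, $l$ are bounded in terms of $d$ and $d'$. By \cite{fin}, Theorem 1.1, we have $\pi_A=X\circ A^{\circ s}$ with $\deg X$ bounded in terms of $d$, and $X$ can replace $\pi_A$. The same applies to $\pi_B$, and it remains to use the Chevalley theorem.
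\end{proof}

\section{Curves of small degree}
In this section we prove the following criterion. All constants depend on $A$ and $B$ only.

\begin{theorem}\label{chain}
For non-special functions $A$ and $B$ there is a constant $c$ with the following property. Let $\cC$ be an irreducible curve that is not a line, and $\Delta\geq3$. If the curves $(A^{\circ i},B^{\circ j})(\cC)$ and $(A^{\circ i'},B^{\circ j'})(\cC)$ have degree at most $\Delta$, and
$$\max\{|i-i'|,|j-j'|\}\geq c\log^4\Delta,$$
then $\cC$ is preperiodic.
\end{theorem}

The proof rests on two lemmas. The first is a quantitative version of an orbifold argument of Pakovich (see \cite{inv}, Section 6). We write $d=\deg A$.

\begin{lemma}\label{desc}
If $A$ is not a generalized Latt\`es map, then there is a constant $c$ with the following property. Let $x$ and $w$ be non-constant meromorphic functions on a compact Riemann surface of genus at most $\Delta^2$, where $\Delta\geq 3$. Set $x_i=A^{\circ i}(x)$ and $s=\lceil c\log^2\Delta\rceil$. If $a\geq s$ and $[\C(x_a,w):\C(x_a)]\leq\Delta$, then $w\in\C(x_{a-s})$.
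\end{lemma}
\begin{proof}
Let $h_i:X_i\to\P^1$ be the covering corresponding to $\C(x_i,w)/\C(x_i)$, and $D_i$ its degree. We have
$$dD_i=D_{i+1}\,[\C(x_i,w):\C(x_{i+1},w)],$$
and the last factor is an integer not exceeding $d$. Thus either $D_i=D_{i+1}$ or $D_i\leq(1-1/d)D_{i+1}$, and the second case occurs for at most $d\log\Delta$ indices $i<a$. Therefore $D_i$ has a constant value $D$ on an interval $I\subset[a-s,a]$ of length at least $c_1\log\Delta$, where $c_1$ can be made arbitrarily large by the choice of $c$. It is enough to show that $D=1$.

Assume that $D>1$. For $i\in I$, define an orbifold $\O_i$ by letting $\nu_i(z)$ be the least common multiple of the local degrees of $h_i$ over $z$. Then $\nu_i\not\equiv1$. Since $D_i=D_{i+1}$, the surface $X_i$ is the whole normalized fiber product of $A$ and $h_{i+1}$. Hence the local degrees of $h_i$ over $z$ are the numbers $e/\gcd(e,\deg_zA)$, where $e$ runs over the local degrees of $h_{i+1}$ over $A(z)$. It follows that $A:\O_i\to\O_{i+1}$ is a minimal holomorphic map.

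The genus of $X_i$ is at most $\Delta^2$, so by the Riemann--Hurwitz formula $\O_i$ has at most $4\Delta^2$ singular points, and $\chi(\O_i)\geq-4\Delta^2$. If $\chi(\O_i)<0$, then $\chi(\O_{i-k})\leq-d^k/42$. Thus, after removing the first $O(\log\Delta)$ indices from $I$, we have $\chi(\O_i)\geq0$ on $I$. After removing three more, all singular points of $\O_i$ are critical values of $A^{\circ3}$, since otherwise $\O_{i-3}$ would have at least $d^3>4$ singular points.

Let $m_i$ be the least common multiple of the values of $\nu_i$. In the cases $\{l,l\}$ and $\{2,2,l\}$, the local monodromy of order $l$ generates a normal subgroup of the monodromy group of $h_i$, so all its cycles have the same length and $l\leq D$. Hence $m_i\leq\max\{30,2\Delta\}$. Since $m_i$ divides $m_{i+1}$, it takes $O(\log\Delta)$ values, and each value leaves $O(1)$ possibilities for $\O_i$. For large $c_1$ we obtain $\O_i=\O_j$ for some $i<j$. Then $A^{\circ(j-i)}$ is a generalized Latt\`es map, a contradiction.
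\end{proof}

We call $U$ a {\it right factor} of $F$ if $F\in\C(U)$. For polynomials and for tame rational functions, the next lemma follows from \cite{zm} and \cite{tame}. Our proof uses the theorem of Levin in a way similar to \cite{lp} and \cite{dfg}. Let $\mu=\mu_A$ be the measure of maximal entropy of $A$, and $J$ the Julia set. Levin's theorem (\cite{lev}; see \cite{dfg}, Theorem 2.1) implies the following for non-special $A$. A normal family of holomorphic maps $\tau$ on a disc meeting $J$ is finite, provided that it has no constant limits, and that $\tau^*\mu=\mu$ and $\tau^{-1}(J)=J$ on the disc for every $\tau$.

Distances on $\P^1$ are chordal, $\mathbb D(z,r)$ denotes a disc, and $\omega$ is the spherical area of total mass one.

\begin{lemma}\label{right}
If $A$ is non-special, then there is an integer $c$ such that every right factor $U$ of an iterate of $A$ with $\deg U\leq d^m$ is a right factor of $A^{\circ(m+c)}$.
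\end{lemma}
\begin{proof}
Let $u=\deg U$, and let $S$ be the normalization of the possibly reducible curve $U(x)=U(y)$. The functions $p=A^{\circ m}(x)$ and $q=A^{\circ m}(y)$ on $S$ have degree $D=ud^m$. The total ramification of $x:S\to\P^1$ is at most $u(2u-2)$. Hence that of $p$ is at most $u(2u-2)+u(2d^m-2)\leq4D$, and the same holds for $q$. By assumption, $A^{\circ N}\circ p=A^{\circ N}\circ q$ for some $N$. Thus $\eta=p^*\mu/D=q^*\mu/D$ is a probability measure on $S$.

Fix a small $r$ such that all discs of radius $r$ have $\mu$-measure less than $1/40$. Call $t\in S$ {\it good for $p$} if $p$ has an inverse branch on $\mathbb D(p(t),r)$ sending $p(t)$ to $t$, and the map $\tau=q\circ p^{-1}$ on this disc satisfies $\int\tau^*\omega\leq1/2$. Let $\beta$ be the direct image under $p$ of the sum of $q^*\omega$ and the ramification divisor of $p$. Its mass is at most $5D$. A connected covering of a disc of degree $k\geq2$ has total ramification at least $k/2$. Therefore at most $2\beta(\mathbb D(z,r))$ points of $p^{-1}(z)$ are not good. Integrating with respect to $\mu$, we see that the points that are not good for $p$ have $\eta$-measure less than $1/4$. By symmetry, the set $S_0$ of points of $p^{-1}(J)$ that are good for both $p$ and $q$ has measure greater than $1/2$.

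Holomorphic maps $\tau$ on a disc with $\int\tau^*\omega\leq1/2$ have locally uniformly bounded spherical derivatives (\cite{hay}, Theorem 6.1). For $t\in S_0$ this applies both to $\tau$ and to its local inverse. So the derivative of $\tau$ at $p(t)$ is also bounded below by a positive constant depending only on $r$. Cover $J$ by finitely many discs $\mathbb D(z_i,r/4)$ with $z_i\in J$. For fixed $i$, consider the restrictions to $\mathbb D(z_i,r/2)$ of all maps $\tau$ arising from all $U$, $m$, and $t\in S_0$ with $p(t)\in\mathbb D(z_i,r/4)$. They form a normal family without constant limits, and each satisfies $A^{\circ N}\circ\tau=A^{\circ N}$ for some $N$. By Levin's theorem the family is finite. Consequently, one value $N=c$ serves for all $U$, $m$, and $t$.

Thus $A^{\circ(m+c)}(x)=A^{\circ(m+c)}(y)$ on every component of $S$ that meets $S_0$. A component on which $x$ has degree $k$ has measure $k/u$. Hence, for general $x$, this equality holds for more than half of the $u$ solutions $y$ of $U(y)=U(x)$. The number of such solutions is $[\C(z):\C(U,A^{\circ(m+c)})]$, which divides $u$. It therefore equals $u$, so $A^{\circ(m+c)}\in\C(U)$.
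\end{proof}

\begin{proof}[Proof of Theorem \ref{chain}]
We lift $A$, $B$, and $\cC$ by means of Theorem \ref{pak}, 2). This multiplies $\Delta$ by a constant, and allows us to assume that $A$ and $B$ are not generalized Latt\`es maps. On a curve of degree at most $\Delta$, the ratio of the degrees of the two coordinates lies between $1/\Delta$ and $\Delta$. Hence $a=i'-i$ and $b=j'-j$ satisfy
$$|a\log\deg A-b\log\deg B|\leq2\log\Delta.$$
Exchanging the two curves if necessary, we may assume that $a,b\geq c_1\log^4\Delta$, with $c_1$ as large as we wish. We may also replace $\cC$ by $(A^{\circ i},B^{\circ j})(\cC)$. Then $\cC$ has genus at most $\Delta^2$. Let $x,y$ be the coordinates on $\cC$, and $x_i=A^{\circ i}(x)$, $y_i=B^{\circ i}(y)$.

By Lemma \ref{desc} applied to $B$, we have $x_a\in\C(y_{b-s})$ with $s=O(\log^2\Delta)$. Set $b_0=b-s-M$, where the constant $M$ will be chosen below. Then
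$$[\C(x_a,y_{b_0}):\C(x_a)]\leq\Delta'=\Delta(\deg B)^{s+M}.$$
Since $\log^2\Delta'=O(\log^4\Delta)$, Lemma \ref{desc} applied to $A$ and $\Delta'$ gives $y_{b_0}=U(x)$ for some rational function $U$. It follows that the functions $U_i=B^{\circ i}\circ U$, $0\leq i\leq M$, are right factors of $A^{\circ a}$. By Lemma \ref{right},
$$A^{\circ m_i}=V_i\circ U_i,\qquad m_i=\lceil\log_d\deg U_i\rceil+c_2,$$
where $c_2$ is a constant and $\deg V_i\leq e=d^{c_2+1}$. Cancelling $U_i$, we obtain
\begin{equation}\label{vv}
A^{\circ(m_j-m_i)}\circ V_i=V_j\circ B^{\circ(j-i)},\qquad 0\leq i<j\leq M.
\end{equation}

Since $B$ is not conjugate to a power, there is $k$ such that $B^{\circ k}$ has at least $4e$ distinct critical points. The differences $m_{i+k}-m_i$ do not exceed $k'=\lceil k\log_d\deg B\rceil$. The function $V_i$ has at most $2e-2$ critical points. So for $i\leq M-k$, equality \eqref{vv} with $j=i+k$ shows that $V_i$ maps at least $2e+1$ critical points of $B^{\circ k}$ to critical points of $A^{\circ k'}$. A function of degree at most $e$ is determined by its values at $2e+1$ points. Thus these $V_i$ belong to a finite set that depends only on $A$ and $B$. For a suitable $M$ we get $V_i=V_j$ with $i<j$. By \eqref{vv}, the graph $x=V_i(y)$ is then periodic, and this graph is $(A^{\circ m_i},B^{\circ(b_0+i)})(\cC)$.
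\end{proof}

\section{Galois orbits of periodic points}
In this section and the next, $A$ and $B$ are defined over a number field $K\subset\C$, and constants may depend on $A$, $B$, $K$. The symbol $\mathbf E$ denotes the mean over $g\in\Gal(\Qb/K)$ with respect to the Haar probability measure. The {\it degree} of an algebraic point is its degree over $K$. For a real function $u$ on $\P^1$, we denote by $\|u\|$ the larger of $\sup|u|$ and the Lipschitz constant of $u$, and we write $\mu(u)=\int u\,d\mu$.

The following theorem is a version of the quantitative equidistribution theorem of Yap \cite{yap}, and part 2) of Corollary \ref{one} below goes back to Favre and Rivera-Letelier \cite{frl}. Since the degrees of $A$ and $B$ may differ, we give a direct proof. It uses determinants built from iterates, as in \cite{bak}.

\begin{theorem}\label{equi}
There is a constant $c$ with the following property. If $M\geq2$ and $\|u\|,\|v\|\leq M$, then there is a curve $H$ over $K$ of degree at most $M^c$ such that
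$$\big|\E u(gx)v(gy)-\mu_A(u)\mu_B(v)\big|\leq1/M$$
for all periodic points $x$ of $A$ and $y$ of $B$ with $(x,y)\notin H$.
\end{theorem}

Let $\mathbf A:\C^2\to\C^2$ be a homogeneous lift of $A$ over $K$, and let
$$G=\lim_{i\to\infty} d^{-i}\log\|\mathbf A^{\circ i}\|$$
be its Green function. It is a potential of $\mu=\mu_A$, and $G-\log\|\cdot\|$ is a H\"older function on $\P^1$ with some exponent $\alpha\leq1$ (\cite{ds}, Section 1.2). In particular, $\mu(\mathbb D(z,r))=O(r^\alpha)$.

For $N=d^k$, $k\geq1$, and $\xi\in\C^2$, set
$$\mathbf m(\xi)=(\xi_0^{d-1},\xi_0^{d-2}\xi_1,\dots,\xi_1^{d-1}),\qquad \mathbf e(\xi)=\bigotimes_{i=0}^{k-1}\mathbf m(\mathbf A^{\circ i}\xi)\in\C^N.$$
The coordinates of $\mathbf e$ are a basis of the forms of degree $N-1$. Indeed, they are proportional to the products $\prod_{i<k}(A^{\circ i})^{a_i}$, $0\leq a_i<d$, which form a basis of $\C(z)$ over $\C(A^{\circ k})$. Since $G\circ\mathbf A=dG$, we have
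\begin{equation}\label{norm}
\log\|\mathbf e(\xi)\|=(N-1)G(\xi)+O(\log N).
\end{equation}
For $x\in\P^1$, let $\mathbf e(x)$ be a unit vector in the corresponding direction. The resulting map $\P^1\to\P^{N-1}$ has Lipschitz constant $N^{O(1)}$. Since periodic points have bounded height, it sends them to points of logarithmic height $O(\log N)$.

For $s$ points of a projective space, let $\vol$ be the norm of the exterior product of unit vectors representing them. Suppose that $p_1,\dots,p_s$ are linearly independent algebraic points of height at most $h$, where Hermitian norms are used at the infinite places. Then
\begin{equation}\label{liou}
\E\log\vol(gp_1,\dots,gp_s)\geq-[K:\Q]\,sh.
\end{equation}
Indeed, the analogue of $\log\vol$ is non-positive at every place. Its weighted sum over all places is the height of the exterior product minus the sum of the heights of the $p_i$, and so is at least $-sh$.

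We denote by $X^\e$ the $\e$-neighborhood of a set $X\subset\P^1$.

\begin{lemma}\label{loc}
Let $N$ be sufficiently large, and $N^{-\alpha/24}\leq\e\leq1/2$. For every $X\subset\P^1$ there is a subspace $W\subset\C^N$ of dimension at most $(\mu(X^\e)+2\e)N$ such that the distance from $\mathbf e(x)$ to $W$ is at most $\exp(-\sqrt N)$ for all $x\in X$.
\end{lemma}
\begin{proof}
Divide the sphere into $O(N^{2/3})$ cells of diameter at most $N^{-1/3}$. In each cell $R$ that meets $X^{\e/2}$, choose a point with multiplicity $\lceil N(\mu+\e\omega)(R)\rceil$. We obtain a divisor $Z$ of degree at most $(\mu(X^\e)+2\e)N$. Let $W$ be the common kernel of the linear functionals $f$ for which the form $f\circ\mathbf e$ vanishes on $Z$, with multiplicities. Then $\dim W\leq\deg Z$.

Take such a functional of norm one, and consider the function
$$w=\log|f\circ\mathbf e|-(N-1)G$$
on $\P^1$. By \eqref{norm}, $w(x)=\log|f(\mathbf e(x))|+O(\log N)$, so that $w\leq O(\log N)$ everywhere. Let $x\in X$. After a rotation we may assume that $x=0$. Let $\bar w(r)$ be the mean of $w$ on the circle $|z|=r$, and set
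$$\rho=N^{-1/6},\qquad \kappa(z)=\log^+\frac{\e/2}{\max\{|z|,\rho\}}.$$
The function $\kappa$ is non-negative, has Lipschitz constant $O(1/\rho)$, and satisfies $\omega(\kappa)\geq\delta\e^2$ for an absolute constant $\delta>0$. By the Jensen formula,
$$\bar w(\e/2)-\bar w(\rho)\geq\int\kappa\,dZ-N\mu(\kappa)\geq\delta N\e^3-O(N^{5/6}).$$
Since $\log|f\circ\mathbf e|$ is subharmonic and $G$ is H\"older, $w(0)\leq\bar w(\rho)+O(N\rho^\alpha)$. Therefore
$$w(0)\leq-\delta N^{1-\alpha/8}+O(N^{1-\alpha/6}),$$
and $|f(\mathbf e(x))|\leq\exp(-\sqrt N)$ for large $N$. The distance from $\mathbf e(x)$ to $W$ is the supremum of these numbers over $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{equi}]
Choose $\alpha$ suitable for both functions, and let $\e>0$ be small. Let $N_A$ and $N_B$ be the least powers of $\deg A$ and $\deg B$ exceeding $\e^{-24/\alpha}$, and $D=N_AN_B$. We claim that, for any Borel sets $X$ and $Y$, the pairs of periodic points violating the inequality
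\begin{equation}\label{box}
\E 1_X(gx)1_Y(gy)\leq\mu_A(X^\e)\mu_B(Y^\e)+5\e
\end{equation}
lie on a curve of degree less than $\max\{N_A,N_B\}$.

Otherwise there are $D$ such pairs for which the vectors $\mathbf e_A(x)\otimes\mathbf e_B(y)$ are linearly independent. Let $\vol(g)$ be the volume of the vectors attached to their conjugates under $g$, and $t(g)$ the number of these conjugates lying in $X\times Y$. Let $W$ be the tensor product of the subspaces given by Lemma \ref{loc}. Then
$$\dim W\leq D\big(\mu_A(X^\e)\mu_B(Y^\e)+4\e\big)\leq\E t(g)-\e D.$$
The $t(g)$ vectors in question lie within $\eta=2\exp(-\e^{-12/\alpha})$ of $W$. Decompose each into its projection to $W$ and a remainder, and expand the exterior product. A non-zero term contains at most $\dim W$ projections, so
$$\vol(g)\leq2^D\eta^{\,t(g)-\dim W}.$$
Now \eqref{liou} gives $\e\log(1/\eta)=O(\log D)=O(\log(1/\e))$, which is false for small $\e$. This proves the claim.

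Suppose first that $u$ and $v$ are non-negative and $\|u\|,\|v\|\leq1$. The sets $X_i=\{u\geq i\e\}$, $1\leq i\leq1/\e$, satisfy
$$u-\e\leq\e\sum_i1_{X_i},\qquad\e\sum_i1_{X_i^\e}\leq u+\e,$$
and similarly for $v$. Summing \eqref{box} over these sets, we find that
$$\E u(gx)v(gy)-\mu_A(u)\mu_B(v)\leq O(\e)$$
outside a curve of degree $\e^{-O(1)}$. In the general case, apply this to the four pairs formed from $u_\pm=(1\pm u/M)/2$ and $v_\pm=(1\pm v/M)/2$. The four left sides add up to zero, so each is $O(\e)$ in absolute value. Hence the error for $u,v$ is $O(M^2\e)$, and we take for $\e$ a small constant multiple of $M^{-3}$. Finally, the pairs violating the required inequality form a Galois invariant set, so the curve can be chosen over $K$.
\end{proof}

\begin{corollary}\label{one}
There are constants $c,\delta>0$ such that the following holds.
\begin{enumerate}
\item[1)] For $M\geq2$, at most $M^c$ periodic points of $A$ have degree at most $M$.
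\item[2)] The mean of $u$ over a finite Galois invariant set $Z$ of periodic points of $A$ is $\mu(u)+O(\|u\|\,|Z|^{-\delta})$.
\end{enumerate}
\end{corollary}
\begin{proof}
Apply Theorem \ref{equi} with $v=1$. If $|\E u(gx)-\mu(u)|>1/M$, then $H$ contains the vertical line through $x$. Thus there are at most $M^c$ such points. For 2), normalize $\|u\|=1$ and take $M=|Z|^{1/(c+1)}$. For 1), choose $M^{O(1)}$ non-negative functions $u$ with $\|u\|\leq M^{O(1)}$ and $\mu(u)<1/(2M)$, such that the sets $\{u=1\}$ cover the sphere. A point of degree at most $M$ satisfies $\E u(gx)\geq1/M$ for one of them. For each $u$ this leaves $M^{O(1)}$ points.
\end{proof}

The exponent of a cycle is the mean over this cycle of $\varphi=\log\|DA\|$, the logarithm of the spherical derivative. Since $\varphi$ is unbounded, we compare it with $\varphi_T=\max\{\varphi,-T\}$, $T\geq0$. It is essential that the next estimate does not depend on the period. Superattracting cycles are included among the attracting ones.

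\begin{lemma}\label{sing}
There is $\delta>0$ with the following property. If $Z$ is a Galois invariant union of $s$ non-attracting cycles of the same period, then the mean of $\varphi_T-\varphi$ over $Z$ is $O(e^{-\delta T}+s^{-\delta})$.
\end{lemma}
\begin{proof}
Let $m$ be the period, and $D=|Z|=sm$. Fix a critical point $p$, and let $q(t)$ be the number of points in $Z_t=Z\cap\mathbb D(p,e^{-t})$. Near $p$, the function $\|DA\|$ is comparable with a positive power of the distance to $p$. Thus it suffices to prove the stated bound for $D^{-1}\int_T^\infty q(t)\,dt$. We use three estimates.

First, $q(t)=0$ for $t$ greater than a constant multiple of $m$, because $\varphi$ is bounded above and its sum over each cycle in $Z$ is non-negative.

Second, Corollary \ref{one}, applied to a bump function of width $\max\{e^{-t},D^{-\delta/2}\}$, gives
\begin{equation}\label{q1}
q(t)/D=O(e^{-\delta_1t}+D^{-\delta_1})
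\end{equation}
for some $\delta_1>0$.

Third, we claim that
\begin{equation}\label{q2}
q(t)\leq1+O(t^{-2}D\log2D).
\end{equation}
We may assume that $t$ is large and $q(t)\geq2$. Let $e^\kappa>1$ be a Lipschitz constant of $A$, and $l=\lfloor t/(2\kappa)\rfloor$. We begin with an argument of Przytycki \cite{prz}. Since $p$ is critical, for $1\leq j\leq l$ the image of $\mathbb D(p,2e^{-t})$ under $A^{\circ j}$ has diameter $O(e^{-3t/2})$. If this image met $Z_t$, the disc would be mapped compactly into itself and could not contain a non-attracting periodic point. Since $A$ is injective on $Z$, it follows that the sets $A^{\circ j}(Z_t)$, $0\leq j\leq l$, are disjoint. Each has $q(t)$ points and diameter at most $2e^{-t/2}$.

Let $N$ be the least power of $d$ with $N\geq D$. The vectors $\mathbf e(z)$, $z\in Z$, are linearly independent. Since $Z$ is Galois invariant, their volume is at least $N^{-O(D)}$ by \eqref{liou}. On the other hand, subtracting a suitable multiple of one vector of each cluster $A^{\circ j}(Z_t)$ from the others, we see that the volume is at most
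$$\big(N^{O(1)}e^{-t/2}\big)^{(q(t)-1)(l+1)}.$$
The exponent here is at most $D$. Hence $(q(t)-1)(l+1)t=O(D\log2D)$, which proves \eqref{q2}.

Using \eqref{q1} for $t\leq D^{\delta_1/2}$ and \eqref{q2} for the remaining $t=O(m)$, we obtain
$$\frac1D\int_T^\infty q(t)\,dt=O\Big(e^{-\delta_1T}+D^{-\delta_1/2}\log2D+\frac mD\Big).$$
Since $D\geq s$ and $m/D=1/s$, the lemma follows.
\end{proof}

\section{The functions $\ell_x$}
We now assume that $A$ and $B$ are non-special. We enlarge $K$ so that their attracting periodic points, which are finite in number, are defined over $K$, as well as the function $Q$ and the semiconjugacy for $A$ from Theorem \ref{base}. For a periodic point $x$, define a function on $\Gal(\Qb/K)$ by
$$\ell_x(g)=\ell(gx).$$
If $x$ is attracting, then $\ell_x$ is constant. Otherwise no conjugate of $x$ is attracting, and $0\leq\ell_x\leq O(1)$.

We say that a statement holds for {\it almost all} periodic points $x$ of $A$ if the number of exceptions of period at most $n$ is at most $\exp(O(n^{4/5}))$. Below, $n$ denotes the exact period of $x$. Since finitely many points can be ignored, we assume that $n$ is large and $x$ is non-attracting.

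\begin{theorem}\label{cov}
For almost all periodic points $x$ of $A$ the following holds. If $y$ is any non-attracting periodic point of $B$, then either $(x,y)$ lies on an $(A,B)$-preperiodic curve, or
$$|\Cov(\ell_x,\ell_y)|\leq c\,n^{-3/2}\,\E\ell_y,$$
where $c$ does not depend on $x$ and $y$.
\end{theorem}

\begin{theorem}\label{var}
There is $\delta>0$ such that $\Var\ell_x\geq\delta/n$ for almost all periodic points $x$ of $A$.
\end{theorem}

We first explain how the logarithmic singularities are removed. For a periodic point $z$, let $s(z)$ be the number of conjugates of its cycle. By Corollary \ref{one}, 1), for almost all $x$ the degree of $x$, and hence also $s(x)$, exceeds any prescribed power of $n$.

Fix $b\geq2$. Let $T$ be a sufficiently large constant multiple of $\log n$, and set
$$u=\varphi_T-\mu(\varphi_T).$$
Then $\mu(u)=0$, $\|u\|=n^{O(1)}$, and $\sup|u|=O(\log n)$. For a non-attracting periodic point $z$, let $u_z(g)$ be the mean of $u$ over the cycle of $gz$. The functions $u_z$ are uniformly bounded, since the mean of $\varphi_T$ over such a cycle lies between $0$ and $\sup\varphi$. By Lemma \ref{sing} and Corollary \ref{one}, 2), if $s(z)$ exceeds a suitable power of $n$, then
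\begin{equation}\label{trunc}
\E\ell_z=\mu(\varphi_T)+O(n^{-b}),\qquad\E\big|\ell_z-\E\ell_z-u_z\big|=O(n^{-b}),
\end{equation}
whatever the period of $z$. We call $u$ the {\it truncation of order $b$}.

\begin{lemma}\label{small}
Fix $a\geq0$. For almost all $x$ we have $\Cov(\ell_x,h)=O(n^{-2}\,\E|h|)$, uniformly for all functions $h$ that are constant on the left cosets of an open subgroup $\Gamma\subset\Gal(\Qb/K)$ of index at most $n^a$.
\end{lemma}
\begin{proof}
Set $b=a+2$. Since $\sup|h|\leq n^a\,\E|h|$, it is enough to obtain the bound $O(n^{-b})$ when $\E h=0$ and $\sup|h|\leq1$. Let $u$ be the truncation of order $b$. Theorem \ref{equi}, applied to the pair $(A,A)$ and the functions $u,u$, gives a curve $H$ of degree $n^{O(1)}$ outside which the error is at most $n^{-2b}$.

Let $z$ be a point of the cycle of $x$. Averaging over $\Gamma$ and using the Cauchy inequality, we get
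$$\big|\E u(gz)h(g)\big|^2\leq\frac1{|\Gamma z|^2}\sum_{z',z''\in\Gamma z}\E u(gz')u(gz'').$$
If the degree of $x$ exceeds $\deg H$, then no $z'$ lies on a vertical line of $H$. So for each $z'$ at most $\deg H$ pairs $(z',z'')$ lie on $H$, and the right side is at most
$$n^{-2b}+\sup|u|^2\deg H/|\Gamma z|.$$
Since $|\Gamma z|$ is at least $n^{-a}$ times the degree of $x$, this is $O(n^{-2b})$ for almost all $x$. It remains to average over $z$ and apply \eqref{trunc}.
\end{proof}

For periodic points $x$ and $y$, we denote by $x_i$ and $y_j$, $i,j\in\Z$, the successive points of their cycles.

\begin{lemma}\label{ret}
Let $H_n$ be curves over $K$ of degree $n^{O(1)}$. For almost all periodic points $x$ of $A$, and all periodic points $y$ of $B$ of degree greater than $\deg H_n$, the proportion of pairs $(x_i,y_j)$ lying on a component of $H_n$ that is not preperiodic is $O(n^{-8/5}\log^8n)$.
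\end{lemma}
\begin{proof}
No $y_j$ lies on a horizontal line of $H_n$, and for almost all $x$ no $x_i$ lies on a vertical one. Let $l=\lceil n^{4/5}\rceil$. Consider components $\cC,\cC'$ of $H_n$, possibly equal, that are neither lines nor preperiodic, and integer points $(i,j),(i',j')\in[0,l)^2$ at distance at least $c\log^4n$. For a suitable $c$, Theorem \ref{chain} shows that the preimages
$$(A^{\circ i},B^{\circ j})^{-1}(\cC)\qquad\text{and}\qquad(A^{\circ i'},B^{\circ j'})^{-1}(\cC')$$
have no common component. By the B\'ezout theorem, all such intersections together contain $\exp(O(l))$ points. We discard the cycles of period $n$ that contain the first coordinate of one of these points.

For the remaining $x$ and any $y$ as in the lemma, the indices $(i,j)$ in question that lie in a given $l\times l$ square of $\Z^2$ form a set of diameter $O(\log^4n)$. Hence there are $O(\log^8n)$ of them. Averaging over the squares proves the lemma.
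\end{proof}

\begin{proof}[Proof of Theorem \ref{cov}]
Let $u$ and $v$ be the truncations of order two for $A$ and $B$. Let $H_n$ be a curve of degree $n^{O(1)}$ given by Theorem \ref{equi} for $u,v$, with error at most $n^{-2}$. Choose $a$ so large that $n^a\geq\deg H_n$, and that \eqref{trunc} holds for $B$ and $y$ whenever $s(y)>n^a$.

If $s(y)\leq n^a$, we apply Lemma \ref{small} to $h=\ell_y$, taking for $\Gamma$ the stabilizer of the cycle of $y$.

Let $s(y)>n^a$. The Lyapunov exponent of $\mu_B$ is at least $\frac12\log\deg B$. So by \eqref{trunc} the mean $\E\ell_y$ is bounded below by a positive constant. Furthermore, if $m$ is the period of $y$, then \eqref{trunc} gives
\begin{equation}\label{sum}
\Cov(\ell_x,\ell_y)=\frac1{nm}\sum_{i=1}^n\sum_{j=1}^m\E u(gx_i)v(gy_j)+O(n^{-2}).
\end{equation}
The terms with $(x_i,y_j)\notin H_n$ are $O(n^{-2})$, and all terms are $O(\log^2n)$. If $(x,y)$ lies on no preperiodic curve, then neither does any $(x_i,y_j)$. By Lemma \ref{ret}, the right side of \eqref{sum} is then $O(n^{-8/5}\log^{10}n)=O(n^{-3/2})$.
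\end{proof}

\begin{proof}[Proof of Theorem \ref{var}]
Let $\pi\circ A=Q^{\circ k}\circ\pi$ be as in Theorem \ref{base}. Unless $x$ is a critical point of $\pi$, we have $\ell_x=k\,\ell_{\pi(x)}$. Moreover, the period of $\pi(x)$ under $Q$ divides $kn$. Therefore we may assume that $A=Q$.

We use \eqref{sum} with $B=A$, $y=x$, and $v=u$. Choose $j_0=O(\log n)$, tending to infinity, such that $d^{j_0}\geq\deg H_n$. By Theorem \ref{base}, 2), a preperiodic component of $H_n$ is contained in a curve $A^{\circ p}(z)=A^{\circ q}(w)$. Comparing the degrees of the coordinates on this component, we see that $|p-q|\leq j_0$. If the component contains $(x_i,x_j)$, then $i+p\equiv j+q\pmod n$. Thus, as in the previous proof, the pairs $(i,j)$ at distance greater than $j_0$ modulo $n$ contribute $O(n^{-3/2})$ to \eqref{sum}.

For $0\leq j\leq j_0$, the function $u\cdot(u\circ A^{\circ j})$ has norm $n^{O(1)}$. By Corollary \ref{one}, for almost all $x$ its mean over the conjugates of each $x_i$ differs from its integral by $O(1/n)$. Hence
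\begin{equation}\label{gk}
n\Var\ell_x=\mu(u^2)+2\sum_{j=1}^{j_0}\mu\big(u\cdot(u\circ A^{\circ j})\big)+o(1).
\end{equation}
As $n\to\infty$, the functions $u$ converge in $L^2(\mu)$ to $\psi=\varphi-\mu(\varphi)$. They are bounded in $L^1(\omega)$, and satisfy $dd^cu\geq-c\,\omega$ with $c$ independent of $n$. By the exponential decay of correlations for such functions (\cite{ds}, Theorem 1.35), the $j$th term in \eqref{gk} is $O(d^{-j})$ uniformly in $n$. So the right side tends to
$$\mu(\psi^2)+2\sum_{j\geq1}\mu\big(\psi\cdot(\psi\circ A^{\circ j})\big),$$
the asymptotic variance of the Birkhoff sums of $\psi$. This number is non-negative. If it vanishes, then these sums are bounded in $L^2(\mu)$, whence $\psi=f\circ A-f$ for some $f\in L^2(\mu)$. By the theorem of Zdunik \cite{zd}, this equality is possible only for special $A$. Thus the limit is positive.
\end{proof}

\section{The set $L(A)$}
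\begin{proof}[Proof of Theorem \ref{few}]
We prove 1), beginning with a reduction to algebraic coefficients. The tuple of functions $A,\bar A,B_1,\bar B_1,\dots,B_k,\bar B_k$ is a generic point of an irreducible affine variety $V$ over $\Qb$ in a product of spaces $\Rat_d$. All these functions are non-special, and neither of the first two is commensurable with any of the others. By Corollary \ref{con}, some point of $V(\Qb)$ has the same properties. Extend the corresponding homomorphism $\Qb[V]\to\Qb$ to a place of $\C$ with residue field $\Qb$, and denote reduction at this place by a star.

Each function $F$ of the tuple has good reduction $F^*$. The fixed points of $F^{\circ n}$, with their multiplicities and multipliers, reduce to those of $(F^*)^{\circ n}$. So two distinct periodic points can have the same reduction only if this reduction is parabolic. There are finitely many parabolic points, and their multiplicities as fixed points of iterates are bounded. Therefore, outside a finite set of periodic points, the map $x\mapsto x^*$ is injective and preserves exact periods.

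Choose a number field $K$ satisfying the assumptions of Section 5 for all the reduced functions. For almost all periodic points $x$ of $A$, the point $x^*$ of $A^*$ and the point $\bar x^*$ of $\bar A^*$ are non-attracting and have the same period $n$ as $x$. Moreover, they satisfy the conclusions of Theorem \ref{var}, and of Theorem \ref{cov} with respect to each of the reduced functions. Set
$$h=\ell_{x^*}+\ell_{\bar x^*}.$$
If $(x^*,\bar x^*)$ lies on a preperiodic curve, then by Lemma \ref{mult} the two summands are positive multiples of each other. If not, their covariance is $O(n^{-3/2})$. In both cases, for large $n$,
\begin{equation}\label{low}
\Var h\geq\delta/n
\end{equation}
with a constant $\delta>0$.

Assume now that
\begin{equation}\label{rel}
\ell(x)=\sum_yr_y\,\ell(y),
\end{equation}
where the $y$ are repelling periodic points of the $B_i$ and the $r_y$ are positive rational numbers. Since $|\lambda(x)|^2=\lambda(x)\lambda(\bar x)$, clearing denominators and exponentiating expresses a positive power of $\lambda(x)\lambda(\bar x)$ as a product of positive powers of the numbers $\lambda(y)\lambda(\bar y)$. This identity is preserved by the reduction and by $\Gal(\Qb/K)$. Its left side has non-zero reduction, so every factor on the right does too. Taking logarithms of absolute values, we obtain
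$$h=\sum_yr_y(\ell_{y^*}+\ell_{\bar y^*}).$$

The terms corresponding to attracting points $y^*$ or $\bar y^*$ are constant functions. They come from a finite set of points $y$ that does not depend on $x$. For these points, \eqref{rel} gives $r_y\leq\ell(x)/\ell(y)=O(1)$. Thus
$$h=h_0+\sum_zr_z\,\ell_z,$$
where $h_0=O(1)$ is a constant, $r_z>0$, and the $z$ are non-attracting periodic points of the functions $B_i^*$ and $\bar B_i^*$. Taking means, we get $\sum_zr_z\,\E\ell_z=O(1)$. None of these functions is commensurable with $A^*$ or $\bar A^*$, so Theorem \ref{cov} yields
$$\Var h=\sum_zr_z\Cov(h,\ell_z)=O\Big(n^{-3/2}\sum_zr_z\,\E\ell_z\Big)=O(n^{-3/2}).$$
For large $n$ this contradicts \eqref{low}. Hence \eqref{rel} is impossible for almost all $x$.

The proof of 2) is the same, with all complex conjugates omitted and $h=\ell_{x^*}$. In this case the multiplicative identity is given, and \eqref{rel} follows from it by taking absolute values.
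\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Condition 1) implies 2) by Lemma \ref{mult} and the equality $L(A)=L(\bar A)$. Clearly, 2) implies 3). The number of repelling periodic points of $A$ of period at most $n$ grows exponentially, so 3) implies 1) by Theorem \ref{few}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gen}]
Let $\mathcal E$ consist of the special functions of degree $d$, and of the non-special ones that are commensurable with a non-conjugate non-special function of degree $d$. By Corollary \ref{con}, the set $\mathcal E$ is constructible and defined over $\Q$. Let $\mathcal E_d$ be its closure. If $A\notin\mathcal E_d$ and $L(A)\subseteq\Q\cdot L(B)$, then $B$ is non-special, because $L(A)$ spans an infinite-dimensional space (\cite{jxz}). By Theorem \ref{main}, $B$ or $\bar B$ is commensurable with $A$, and hence conjugate to $A$.

It remains to show that $\mathcal E_d\neq\Rat_d$. Since $\mathcal E$ is constructible, it is enough to check that $A\notin\mathcal E$ for $A$ outside a countable union of proper subvarieties. We may therefore assume that $A$ is indecomposable and has no preperiodic critical points. Then $A$ is not a generalized Latt\`es map. Indeed, the corresponding orbifold would have $\chi\geq0$, and its singular set would be forward invariant. As in the proof of Lemma \ref{desc}, this set would consist of critical values of $A^{\circ3}$.

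By a theorem of Ye \cite{ye}, we may also assume that the only functions with the same measure of maximal entropy as $A$ are the iterates $A^{\circ k}$ and, for $d=2$, the functions $\iota\circ A^{\circ k}$, where $\iota$ is the involution with $A\circ\iota=A$. The latter functions commute with no iterate of $A$. If $X$ commutes with an iterate of $A$, then so does $X\circ A$, which therefore has the same measure of maximal entropy as $A$. Hence $X=A^{\circ k}$ for some $k\geq0$.

Thus in the proof of Theorem \ref{base} we can take $F=Q=A$ and $\pi=z$. It follows that every non-special $B$ of degree $d$ commensurable with $A$ is semiconjugate to $A$. Since $A$ is not a generalized Latt\`es map, $B$ is connected to $A$ by a chain of elementary transformations (\cite{inv}, Section 3). Since $A$ is indecomposable, $B$ is conjugate to $A$.
\end{proof}

\section{Examples of functions with the same length spectrum}
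We conclude by showing that Conjecture 1.10 of \cite{jx2} is false. The construction adapts the method of Sunada \cite{sun}, applied to the classical pair of almost conjugate subgroups of the affine group of $\Z/8\Z$. For a parameter $t$, set
$$F=z^3\,\frac{z^8+a}{az^8+1},\qquad a=\frac{11-t}{5+t},\qquad\theta=z+\frac1z,\qquad\zeta=e^{\pi i/4}.$$
Then
$$F(1/z)=1/F(z),\qquad F(\zeta z)=\zeta^3F(z),\qquad F(1)=1,\qquad F'(1)=t.$$
The first equality shows that $A_t\circ\theta=\theta\circ F$ for some rational function $A_t$. This function is odd and has coefficients in $\Q(t)$. Its degree is eleven if $a\neq\pm1,\infty$.

\begin{theorem}\label{ex}
Let $t$ be transcendental with $|t|=1$. Then $A=A_t$ and $B=-A_t$ are non-special and have the same length spectrum, but $S_1(A)$ is different from both $S_1(B)$ and $S_1(\bar B)$.
\end{theorem}
\begin{proof}
For even $n$ we have $A^{\circ n}=B^{\circ n}$. Let $n$ be odd, so that $B^{\circ n}=-A^{\circ n}$, and set $X=F^{\circ n}$. Since $3^n\equiv3\pmod 8$, we have $X(\zeta z)=\zeta^3X(z)$.

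Let $Z$ be the set of eighth roots of unity. Outside $Z$ the map $\theta$ is unramified. So every fixed point of $A^{\circ n}$ outside $\theta(Z)$ lifts either to two fixed points of $X$ or to two fixed points of $1/X$, with the same multiplier and multiplicity. All fixed points of $X$ and $1/X$ outside $Z$ arise in this way. The same holds for $B^{\circ n}$ and the functions $-X$, $-1/X$. But $z\mapsto iz$ conjugates $X$ to $-X$, while $z\mapsto\zeta z$ conjugates $1/X$ to $-1/X$, and both rotations preserve $Z$. Thus the parts of $S_n(A)$ and $S_n(B)$ coming from points outside $\theta(Z)$ coincide.

The function $F$ permutes $Z$, and $|F'|=|t|=1$ on $Z$. Hence all cycles of $A$ and $B$ in $\theta(Z)=\{0,\pm\sqrt2,\pm2\}$ are neutral. It follows that the length spectra coincide, and that $A$ and $B$ are non-special.

The fixed points of $A$ in $\theta(Z)$ are $0,2,-2$, with multipliers $-t,t^2,t^2$. Those of $B$ are $0,\sqrt2,-\sqrt2$, with multipliers $t,-t,-t$. Therefore $S_1(A)\neq S_1(B)$. Finally, $\bar B=-A_{1/t}$. Since $t$ is transcendental, the equality $S_1(A_t)=S_1(-A_{1/t})$ would hold for all but finitely many values of the parameter. However, as $t\to0$ the multiset $S_1(A_t)$ remains bounded, because $A_0$ has degree eleven, whereas $S_1(-A_{1/t})$ contains $1/t$.
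\end{proof}

\begin{thebibliography}{99}
\bibitem{bak} M. Baker, {\it A lower bound for average values of dynamical Green's functions}, Math. Res. Lett. 13 (2006), 245--257.
\bibitem{bea} A. Beaumont, {\it On the centralizers of endomorphisms of the projective line}, arXiv:2512.13523.
\bibitem{chlr} T. Chinburg, E. Hamilton, D. Long, A. Reid, {\it Geodesics and commensurability classes of arithmetic hyperbolic 3-manifolds}, Duke Math. J. 145 (2008), 25--44.
\bibitem{ds} T.-C. Dinh, N. Sibony, {\it Dynamics in several complex variables: endomorphisms of projective spaces and polynomial-like mappings}, Lecture Notes in Math. 1998, Springer, 2010, 165--294.
\bibitem{dfg} R. Dujardin, C. Favre, T. Gauthier, {\it When do two rational functions have locally biholomorphic Julia sets?}, Trans. Amer. Math. Soc. 376 (2023), 1601--1624.
\bibitem{frl} C. Favre, J. Rivera-Letelier, {\it \'Equidistribution quantitative des points de petite hauteur sur la droite projective}, Math. Ann. 335 (2006), 311--361.
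\bibitem{hay} W. K. Hayman, {\it Meromorphic functions}, Clarendon Press, Oxford, 1964.
\bibitem{hug} V. Huguin, {\it Rational maps with rational multipliers}, J. \'Ec. polytech. Math. 10 (2023), 591--599.
\bibitem{jx1} Z. Ji, J. Xie, {\it Homoclinic orbits, multiplier spectrum and rigidity theorems in complex dynamics}, Forum Math. Pi 11 (2023), e11.
\bibitem{jx2} Z. Ji, J. Xie, {\it The multiplier spectrum morphism is generically injective}, arXiv:2309.15382.
\bibitem{jxz} Z. Ji, J. Xie, G.-R. Zhang, {\it Space spanned by characteristic exponents}, arXiv:2308.00289.
\bibitem{jxz2} Z. Ji, J. Xie, G.-R. Zhang, {\it Rigidity of Lyapunov exponents for polynomials}, arXiv:2603.21179.
\bibitem{lev} G. Levin, {\it Symmetries on Julia sets}, Mat. Zametki 48 (1990), no. 5, 72--79.
\bibitem{lp} G. Levin, F. Przytycki, {\it When do two rational functions have the same Julia set?}, Proc. Amer. Math. Soc. 125 (1997), 2179--2190.
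\bibitem{mc} C. McMullen, {\it Families of rational maps and iterative root-finding algorithms}, Ann. of Math. 125 (1987), 467--493.
\bibitem{mil} J. Milnor, {\it On Latt\`es maps}, Dynamics on the Riemann sphere, Eur. Math. Soc., 2006, 9--43.
\bibitem{rec} F. Pakovich, {\it Recomposing rational functions}, Int. Math. Res. Not. (2019), no. 7, 1921--1935.
\bibitem{fin} F. Pakovich, {\it Finiteness theorems for commuting and semiconjugate rational functions}, Conform. Geom. Dyn. 24 (2020), 202--229.
\bibitem{rev} F. Pakovich, {\it Commuting rational functions revisited}, Ergodic Theory Dynam. Systems 41 (2021), 295--320.
\bibitem{inv} F. Pakovich, {\it Invariant curves for endomorphisms of $\P^1\times\P^1$}, Math. Ann. 385 (2023), 259--307.
\bibitem{tame} F. Pakovich, {\it Tame rational functions: decompositions of iterates and orbit intersections}, J. Eur. Math. Soc. 25 (2023), 3953--3978.
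\bibitem{pr} G. Prasad, A. Rapinchuk, {\it Weakly commensurable arithmetic groups and isospectral locally symmetric spaces}, Publ. Math. IH\'ES 109 (2009), 113--184.
\bibitem{prz} F. Przytycki, {\it Lyapunov characteristic exponents are nonnegative}, Proc. Amer. Math. Soc. 119 (1993), 309--317.
\bibitem{reid} A. Reid, {\it Isospectrality and commensurability of arithmetic hyperbolic 2- and 3-manifolds}, Duke Math. J. 65 (1992), 215--228.
\bibitem{ritt} J. F. Ritt, {\it Permutable rational functions}, Trans. Amer. Math. Soc. 25 (1923), 399--448.
\bibitem{sun} T. Sunada, {\it Riemannian coverings and isospectral manifolds}, Ann. of Math. 121 (1985), 169--186.
\bibitem{yap} J. W. Yap, {\it Quantitative equidistribution of small points for canonical heights}, arXiv:2410.21679.
\bibitem{ye} H. Ye, {\it Rational functions with identical measure of maximal entropy}, Adv. Math. 268 (2015), 373--395.
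\bibitem{zd} A. Zdunik, {\it Parabolic orbifolds and the dimension of the maximal measure for rational maps}, Invent. Math. 99 (1990), 627--649.
\bibitem{zh1} G.-R. Zhang, {\it On the multiplier spectrum of polynomials}, arXiv:2511.13437.
\bibitem{zh2} G.-R. Zhang, {\it Generic reconstruction of rational maps from multipliers of periods one and two}, arXiv:2609.07383.
\bibitem{zm} M. Zieve, P. M\"uller, {\it On Ritt's polynomial decomposition theorems}, arXiv:0807.3578.
\end{thebibliography}

\end{document}
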